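\documentclass[10pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\FF}{\mathbf{F}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\SPH}{\mathbf{S}}
\newcommand{\CALB}{\mathcal{B}}
\newcommand{\CALE}{\mathcal{E}}
\newcommand{\CALG}{\mathcal{G}}
\newcommand{\CALM}{\mathcal{M}}
\newcommand{\Inn}{\mathrm{Inn}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{Torsion in rack spaces and in rationally elliptic complexes.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

This paper proves that the loop space homology of every rationally elliptic
finite complex has torsion of bounded exponent,
and that the exponent of the $p$-torsion in its $n$-th homotopy group
grows at most polynomially in $n$.
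The first statement is the homological form of the elliptic half of Moore's conjecture.
That half itself is reduced to the case of complexes with finite homotopy groups.

The motivation comes from the theory of racks and quandles.
Clauwens \cite{clauwens} observed that a covering of the rack space is a loop space,
and used this to show that $p$ annihilates all torsion in the homology
of the dihedral quandle $R_p$.
Bounds independent of the degree have since been found for other quandles.
We show that the existence of such a bound needs no algebraic hypothesis:
it follows from the rational homotopy type of the delooping.
Our results apply also to the homotopy groups of rack spaces,
which are bordism groups of coloured higher dimensional links \cite{frs}.

\section{Introduction.}

\subsection{Definitions and examples.}

By a finite complex we mean a space of the homotopy type of a finite CW complex.
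Homology has integer coefficients unless others are indicated.

\begin{definition}
A simply connected finite complex $Y$ is \emph{elliptic}
if $\pi_*(Y)\otimes\QQ$ has finite total dimension.
It is \emph{odd} if moreover $\pi_*(Y)\otimes\QQ$ is concentrated in odd degrees,
and then this dimension is its \emph{rank}.
It is \emph{rationally contractible} if it is odd of rank zero.
\end{definition}

\begin{definition}
A graded abelian group has \emph{bounded torsion}
if one positive integer annihilates its torsion subgroup in all degrees.
\end{definition}

Here are some elliptic complexes.
\begin{itemize}
\item
Spheres, simply connected compact Lie groups,
and their simply connected homogeneous spaces.
\item
Simply connected finite complexes with finite reduced homology,
such as finite wedges of Moore spaces $S^n\cup_pe^{n+1}$ with $n\geq2$.
These are the rationally contractible ones.
\item
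Any complex obtained from one of these by attaching finitely many cells
without changing the rational homology.
\end{itemize}
So ellipticity restricts the mod $p$ homotopy type very little.
In particular the mod $p$ Betti numbers of $\Omega Y$ may grow exponentially.

\subsection{Rack and quandle homology.}

A \emph{rack} is a set $X$ with an operation $*$ for which every map
$\sigma_b\colon a\mapsto a*b$ is an automorphism of $(X,*)$.
It is a \emph{quandle} if also $a*a=a$.
The $\sigma_b$ generate the group $\Inn(X)$, which acts on $X$ from the right.
A rack with one orbit under this group is \emph{connected}.
Rack homology is the homology of the rack space $BX$ of \cite{frs},
whose construction is recalled in \S5.
For a quandle it contains quandle homology as a direct summand \cite{lithern}.

\subsection{Known facts.}

The following was known about torsion in rack spaces.
\begin{itemize}
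\item
In \cite{lithern} it is shown that $|X|^n$ annihilates the torsion of $H_n(BX)$
for finite racks with homogeneous orbits.
For $R_p$ the exponent is $p$ in all degrees \cite{clauwens}.
\item
Przytycki and Yang \cite{py} obtained the bound $|X|$ for quasigroup quandles,
and proposed that the torsion is bounded for every finite quandle.
Saki and Faghihi \cite{saki} recently proved the bound $|\Inn(X)|$ for connected quandles.
Their proof uses both connectedness and the axiom $a*a=a$.
\item
Nosaka \cite{nosaka} identified the delooping of the monoid of \cite{clauwens}
for connected quandles.
He showed that the homotopy groups of their rack spaces
often have exponentially many cyclic summands.
\end{itemize}

And the following was known about torsion in elliptic complexes.
\begin{itemize}
\item
Moore conjectured that a simply connected finite complex $Y$ is elliptic if and only if
for a given prime $p$ the $p$-torsion of $\pi_*(Y)$ is bounded; see \cite{selick}.
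Boundedness is known for spheres \cite{james,toda,cmn},
for odd primary Moore spaces \cite{neis} and for various special families.
For a given elliptic $Y$ it holds at all but finitely many primes \cite{mcgw}.
\item
If the identity map of a suspension has finite order,
then the exponent of its $n$-th homotopy group grows at most polynomially in $n$.
This is Barratt's theorem \cite{barratt}.
For rationally contractible complexes which are not suspensions,
the bounds that we know of (\cite{barratt} and Appendix A of \cite{burklund})
allow exponential growth.
\item
The loop space homology of a finite complex can have torsion of all orders
\cite{anick,avramov}.
For elliptic $Y$ only finitely many primes occur \cite{mcgw}.
If the mod $p$ Betti numbers of $\Omega Y$ grow polynomially for all $p$,
then $H_*(\Omega Y)$ is Noetherian \cite{fht1} and so has bounded torsion,
but this hypothesis fails already for Moore spaces.
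Levi \cite{levi} found homology exponents for the loop spaces
of $p$-completed classifying spaces of finite groups.
\end{itemize}

\subsection{A sketch of the new results.}

\begin{theorem}
\label{homology}
Let $Y$ be an elliptic complex.
Then $H_*(\Omega Y)$ has bounded torsion,
and its quotient by the torsion is a Noetherian ring.
Moreover for every map from a finite complex to $Y$
the homology of the homotopy fibre has bounded torsion.
\end{theorem}

\begin{theorem}
\label{homotopy}
Let $Y$ be an elliptic complex.
There is an integer $C$ such that, for every prime $p$ and every $n\geq2$,
the $p$-torsion of $\pi_n(Y)$ is annihilated by $p^{C\lceil\log_2n\rceil}$.
\end{theorem}

Both rest on a structure theorem.
A \emph{tower} is a composite of finitely many fibrations
whose fibres are spheres of odd dimension.
Retracts are meant up to homotopy.

\begin{theorem}
\label{structure}
For every elliptic complex $Y$ there is a tower $Z\to Y$ with $Z$ odd.
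Every odd complex $Z$ is a retract of the total space of a tower
\begin{equation}
\label{tower}
E_r\to E_{r-1}\to\dots\to E_0
\end{equation}
where $E_0$ is rationally contractible
and $E_i\to E_{i-1}$ has fibre $S^{k_i}$, with $3\leq k_1\leq\dots\leq k_r$.
\end{theorem}

As a consequence, if all rationally contractible complexes have bounded $p$-torsion
in homotopy, then so have all elliptic complexes.
We do not prove this half of Moore's conjecture:
we cannot remove the logarithm from theorem \ref{homotopy}.

\begin{theorem}
\label{racks}
Let $X$ be a finite connected rack, or a finite quandle with two orbits.
Then $H_*(BX)$ has bounded torsion.
If $X$ is connected then the groups $\pi_n(BX)$ with $n\geq2$
satisfy the bound of theorem \ref{homotopy}.
\end{theorem}

For connected quandles the first assertion follows from \cite{saki},
which gives an explicit bound where we give none.

\subsection{Organization.}

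In \S2 we prove theorem \ref{structure}.
The main idea is to divide an odd complex by its top sphere,
using the space of all unparametrized spheres in it.
In \S3 we treat rationally contractible complexes and deduce theorem \ref{homotopy}.
In \S4 we climb the tower (\ref{tower}) with the help of the Hopf algebra structure,
which gives theorem \ref{homology}.
In \S5 we return to racks.

We use standard rational homotopy theory \cite{fht2} freely,
as well as the fact that a fibration whose base and fibre are finite complexes
has a finite complex as total space.

\section{Towers of odd spheres.}

\subsection{Removing the even homotopy.}

The first proposition is well known.

\begin{proposition}
\label{euler}
Let $Y$ be a finite complex, $m\geq1$ and $e\in H^{2m}(Y;\QQ)$.
Then some nonzero multiple of $e$ is the Euler class
of a complex vector bundle of rank $m$.
\end{proposition}

\begin{proof}
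The map $\Omega S^{2m+1}\to K(\ZZ,2m)$ is a loop map and a rational equivalence.
So a nonzero multiple of $e$ is induced by a map from $Y$
to a finite stage $J$ of the James construction on $S^{2m}$.
It suffices therefore to find a bundle over $J$ with nonzero rational Euler class.

Start with such a bundle over $S^{2m}$.
The obstruction to extending it over the cell of dimension $2mj$
lies in the finite group $\pi_{2mj-1}(BU(m))$.
A self map of $S^{2m}$ of degree $N$ induces a self map of $J$
which has degree $N^j$ on this cell.
By pulling back along such maps we remove the obstructions one after the other.
\end{proof}

\begin{proposition}
\label{odd}
For every elliptic complex $Y$ there is a tower $Z\to Y$ with $Z$ odd.
\end{proposition}

\begin{proof}
Choose $n$ such that $\pi_i(Y)$ is finite for $i>n$.
First pass to the torus bundle whose Chern classes form a basis of $H^2(Y)$.
Its total space is simply connected and has no rational cohomology in degree $2$.

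Suppose we have reached a simply connected $Z$
and that $2m\geq4$ is the first positive even degree with $H^{2m}(Z;\QQ)\neq0$.
Take a nonzero class $e$ in this degree
and pass to the sphere bundle provided by proposition \ref{euler}.
By the Gysin sequence this replaces $H^{2m}$ by $H^{2m}/\QQ e$
and leaves the lower even degrees unchanged.
So after finitely many steps $Z$ has no rational cohomology
in positive even degrees $\leq n$.

Now the cobar construction shows that $H_i(\Omega Z;\QQ)=0$ for odd $i<n$
(compare \cite{baues}).
Since $\pi_*(\Omega Z)\otimes\QQ$ embeds in $H_*(\Omega Z;\QQ)$,
the groups $\pi_i(Z)$ are finite for even $i\leq n$.
They are finite for even $i>n$ as well,
because this is true for $Y$ and for odd spheres.
\end{proof}

\subsection{Dividing by the top sphere.}

In this subsection $Z$ is an odd complex of rank $r>0$,
and $k$ is the largest integer for which $\pi_k(Z)$ is infinite.
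Thus $k$ is odd and $k\geq3$.
We begin with a standard fact about Gottlieb groups, compare \cite{lang}.

\begin{proposition}
\label{gottlieb}
There is a map $\mu\colon S^k\times Z\to Z$ which restricts to the identity on $Z$
and to a class $y$ of infinite order on $S^k$.
\end{proposition}

\begin{proof}
We may assume that $Z$ has one vertex and no $1$-cells.
Take any $y$ of infinite order, and extend $y\vee1$ over the cells $e^k\times e^j$
by induction on $j\geq2$.
The obstruction cocycle has values in the finite group $\pi_{k+j-1}(Z)$.
Composing with a self map of degree $N$ of the factor $S^k$
multiplies both $y$ and this cocycle by $N$.
So each of the finitely many obstructions can be removed.
\end{proof}

\begin{proposition}
\label{divide}
There is an odd complex $Z'$ of rank $r-1$, with $\pi_i(Z')$ finite for $i>k$,
and a fibration $S^k\to E\to Z'$, such that $Z$ is a retract of $E$.
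\end{proposition}

\begin{proof}
Let $\mu$ and $y$ be as in proposition \ref{gottlieb}.
Let $\CALM$ be the space of all free maps $S^k\to Z$ homotopic to $y$,
and let $\CALG$ be the monoid of self maps of $S^k$ of degree one.
It acts on $\CALM$ from the right and on $S^k$ from the left.
Form the two-sided bar constructions
\begin{equation}
\CALB=B(\CALM,\CALG,*),\qquad \CALE=B(\CALM,\CALG,S^k)
\end{equation}
By theorem 7.6 of \cite{may} there are quasifibrations
\begin{equation}
\label{quasi}
S^k\to\CALE\to\CALB,\qquad \CALM\to\CALB\to B\CALG
\end{equation}
Evaluation of maps at points defines $\epsilon\colon\CALE\to Z$.
The formula $z\mapsto(\mu(-,z),*)$ defines a map
$s\colon Z\to\CALM\times S^k\subset\CALE$, and $\epsilon s$ is the identity.

We compute the homotopy groups of $\CALB$.
Evaluation at the base point gives fibrations $\CALM\to Z$ and $\CALG\to S^k$.
Their fibres are components of $\Omega^kZ$ and of $\Omega^kS^k$.
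All homotopy groups of these fibres are finite,
in the first case by the choice of $k$ and in the second case since $k$ is odd.
So $\pi_1(\CALM)$ is finite, and in rational homotopy the map
$\CALG\to\CALM$, $g\mapsto yg$, is identified with $y\colon S^k\to Z$.
From (\ref{quasi}) we see that $\pi_1(\CALB)$ is finite,
that all $\pi_i(\CALB)$ are finitely generated, and that
\begin{equation}
\pi_*(\tilde\CALB)\otimes\QQ\cong(\pi_*(Z)\otimes\QQ)/\QQ y
\end{equation}
where $\tilde\CALB$ is the universal cover.
So we may take for $\tilde\CALB$ a CW complex with finite skeleta.
Its minimal model is an exterior algebra on $r-1$ generators,
so its rational homology vanishes above some degree $n$.
We take $n\geq\dim Z$.

Let $Z'\subset\tilde\CALB$ consist of the $n$-skeleton together with a set of $(n+1)$-cells
whose boundaries form a basis of the rational boundaries in degree $n$.
Then $Z'$ is finite and simply connected,
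and the inclusion is a rational homology equivalence.
So $Z'$ has the required rational homotopy groups.

Let $E$ be the homotopy pullback of $\CALE\to\CALB$ to $Z'$.
The composite $Z\to\CALE\to\CALB$ lifts to $\tilde\CALB$ since $Z$ is simply connected,
and the lift deforms into $Z'$.
Therefore $s$ factors up to homotopy through $E$,
and $E\to\CALE\to Z$ is the required retraction.
\end{proof}

\subsection{The proof of theorem \ref{structure}.}

The first assertion is proposition \ref{odd}.
For the second we use induction on the rank $r$ of $Z$,
including the claim that $k_r$ is the top degree of $\pi_*(Z)\otimes\QQ$.
For $r=0$ take $E_0=Z$.
For $r>0$ take $E\to Z'$ as in proposition \ref{divide}.
By induction there are a tower $E_{r-1}\to\dots\to E_0$ and maps
$Z'\to E_{r-1}\to Z'$ whose composite is homotopic to the identity.
Let $E_r$ be the pullback of $E$ along $E_{r-1}\to Z'$.
Then $E$ is a retract of $E_r$, and hence so is $Z$.
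\qed

\begin{remark}
\label{top}
Each $E_i$ is odd of rank $i$, with rational homotopy in the degrees $k_1,\dots,k_i$.
Indeed the rational homotopy sequences break up for reasons of parity.
In particular the fibre $S^{k_i}\to E_i$ has infinite order and lies in the top degree.
\end{remark}

\section{The homotopy groups.}

\subsection{The stable order of the loop space.}

The following is an analogue for finite complexes of the exponent theorems in \cite{levi}.

\begin{proposition}
\label{stable}
Let $Y$ be rationally contractible.
Then the identity map of the suspension spectrum $\Sigma^\infty\Omega Y$ has finite order.
In particular $\tilde H_*(\Omega Y)$ has finite exponent.
\end{proposition}

\begin{proof}
Model $\Omega Y$ by a topological group $\Gamma$,
and work with modules over the ring spectrum $R=\Sigma^\infty\Gamma_+$ \cite{ekmm}.
The universal $\Gamma$-bundle over $Y$ is contractible,
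and has one free $\Gamma$-cell for each cell of $Y$.
So the sphere spectrum $\SPH$ is a finite cell $R$-module,
and hence so is the fibre $I$ of the augmentation $R\to\SPH$.

As a spectrum $I$ is $\Sigma^\infty\Omega Y$.
Its homotopy groups are finite, because the reduced homology groups of $\Omega Y$ are.
By induction over the cells, the group of homotopy classes of $R$-module maps
from any finite cell module to $I$ is finite.
In particular the identity of $I$ has finite order.
\end{proof}

Barratt's theorem does not apply to $\Sigma\Omega Y$,
since it requires finite order after a single suspension.
We show that finite order after stabilization is enough.

\subsection{Truncations.}

In this subsection and the next $V$ is a connected CW complex with finite skeleta
such that $q$ annihilates the identity of $\Sigma^\infty V$.
So $q$ annihilates $\tilde H_*(V)$.
We write $[N]$ for the self map of a suspension
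which has degree $N$ on the suspension coordinate.

For $m\geq1$ the kernel of $H_m(V^{(m)})\to H_m(V)$ is free abelian.
Its elements are represented by maps $S^m\to V^{(m)}$ which are null in $V^{(m+1)}$,
namely by products of attaching maps.
Attach $(m+1)$-cells to $V^{(m)}$ along a basis.
We get a complex $K_m$ and a map $K_m\to V^{(m+1)}\subset V$.
This map is an isomorphism on $H_i$ for $i\leq m$, and $H_i(K_m)=0$ for $i>m$.
Let $V_m$ be its mapping cone, which is $m$-connected, and put $V_0=V$.
For $m<m'$ the map $K_m\to V$ factors through $K_{m'}$,
so there is a cofibre sequence
\begin{equation}
\label{cofibre}
K_{m,m'}\to V_m\to V_{m'}
\end{equation}
with $K_{m,m'}$ finite of dimension at most $m'+1$.
We write $m(0)=0$, and $m(a)=2^{a-1}$ for $a\geq1$.

\begin{proposition}
\label{truncate}
There is an integer $Q>0$ such that for every $a\geq0$ the self map $[Q]$
of $\Sigma V_{m(a)}$ factors up to homotopy through $\Sigma V_{m(a+1)}$.
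\end{proposition}

\begin{proof}
Let $m\geq1$, and consider the cofibre sequence $V\to V_m\to\Sigma K_m$.
Stably $q$ times the identity of $V_m$ vanishes on $V$,
so it factors through a stable map $\Sigma K_m\to V_m$.
Here the source has dimension at most $m+2$ and the target is $m$-connected.
So the group of such stable maps is an extension of subquotients
of the two groups $H^i(\Sigma K_m;\pi^s_i(V_m))$ with $i=m+1,m+2$.
Both are annihilated by $q$, since $\tilde H_*(K_m)$ is.
Therefore $q^3$ annihilates the stable identity of $V_m$.

Now let $Q$ be a multiple of $q^3$.
The restriction of $[Q]$ to $\Sigma K_{m,2m}$ is a stably trivial map
from a complex of dimension at most $2m+2$ to the $(m+1)$-connected space $\Sigma V_m$.
By Freudenthal's theorem it is null homotopic.
By (\ref{cofibre}) the map $[Q]$ factors through $\Sigma V_{2m}$.
This settles all $a\geq1$.

For $a=0$ note that $\Sigma V$ has finite homotopy groups,
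so that the group $[\Sigma K_{0,1},\Sigma V]$ is finite.
It suffices to take $Q$ divisible by its order as well.
\end{proof}

\subsection{Two ways of doubling.}

\begin{proposition}
\label{suspension}
For $n\geq2$ the group $\pi_n(\Sigma V)$ is annihilated by $Q^{2\lceil\log_2n\rceil}$.
\end{proposition}

\begin{proof}
The first step is the one used in \cite{barratt}.
Let $W$ be connected and $\alpha\in\pi_n(\Sigma W)$.
The map $[Q]$ is the pinch map to a wedge of $Q$ copies of $\Sigma W$,
followed by the fold map.
Expand the image of $\alpha$ in this wedge by the Hilton-Milnor theorem \cite{whitehead}.
Each of the $Q$ components of weight one is $\alpha$.
After folding we get
\begin{equation}
\label{distrib}
Q\alpha=[Q]_*\alpha+\sum_\nu(f_\nu)_*\alpha_\nu
\end{equation}
with $\alpha_\nu\in\pi_n(\Sigma W^{\wedge j_\nu})$ and
$f_\nu\colon\Sigma W^{\wedge j_\nu}\to\Sigma W$, where all $j_\nu\geq2$.

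We say that $W$ has \emph{type} $(a,b)$ if $W=V_{m(a)}\wedge U$,
where $U$ is a $(u-1)$-connected pointed complex with $u\geq0$ and
\begin{equation}
m(a)+1+u\geq2^b
\end{equation}
Thus $V=V_0\wedge S^0$ has type $(0,0)$.
Put $\ell=\lceil\log_2n\rceil$.
We claim that $Q^{\max(0,2\ell-a-b)}$ annihilates $\pi_n(\Sigma W)$
for every $W$ of type $(a,b)$, and we use descending induction on $a+b$.

The space $\Sigma W$ is $(m(a)+1+u)$-connected.
If $a+b\geq2\ell$ then $a>\ell$ or $b\geq\ell$, and in both cases $\pi_n(\Sigma W)=0$.
Otherwise consider (\ref{distrib}).
\begin{itemize}
\item
The self map $[Q]$ of $\Sigma W$ is the smash product
of the self map $[Q]$ of $\Sigma V_{m(a)}$ with the identity of $U$.
By proposition \ref{truncate} it factors through $\Sigma V_{m(a+1)}\wedge U$,
which is the suspension of a space of type $(a+1,b)$.
\item
For $j\geq2$ we have $W^{\wedge j}=V_{m(a)}\wedge(U\wedge W^{\wedge(j-1)})$,
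which has type $(a,b+1)$.
\end{itemize}
So by induction $Q^{2\ell-a-b-1}$ annihilates every term
on the right hand side of (\ref{distrib}).
\end{proof}

\subsection{The proof of theorem \ref{homotopy}.}

If $Y$ is rationally contractible then by proposition \ref{stable}
we can apply proposition \ref{suspension} to $V=\Omega Y$.
The evaluation $\Sigma\Omega Y\to Y$ is surjective on homotopy groups,
so the theorem holds for $Y$.

For odd $k$ the $p$-torsion of $\pi_*(S^k)$ is annihilated by $p^{k-1}$
\cite{james,toda}.
In a fibration of elliptic complexes all homotopy groups are finite in large degrees.
So by the exact homotopy sequence the theorem holds for all three spaces
if it holds for two of them;
the finitely many low degrees only affect the constant.
The same is true if the fibre is a circle.
The statement also passes to retracts.
Now theorem \ref{structure} leads from $E_0$ to $E_r$, then to $Z$, and then to $Y$.
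\qed

\begin{remark}
The same argument shows that $\pi_*(Y)$ has bounded $p$-torsion if $\pi_*(E_0)$ has.
This is the reduction of Moore's conjecture announced in the introduction.
\end{remark}

\section{The homology of the loop space.}

\subsection{Orders in enveloping algebras.}

Let $E$ be an odd complex.
We write $H=H_*(\Omega E)$, and $\bar H$ for its quotient by the torsion.
By \cite{milnorm} the algebra $U=H\otimes\QQ$ is the enveloping algebra
of the Lie algebra $L=\pi_*(\Omega E)\otimes\QQ$, which lives in even degrees.
So multiplication by a nonzero homogeneous $y\in L$ is injective on $U$,
and $U$ is free over $\QQ[y]$.

\begin{definition}
An \emph{order} in $U$ is a graded subring $B$ which spans $U$,
is finitely generated as a group in each degree,
and satisfies $\Delta B\subset B\otimes B$.
\end{definition}

For example $\bar H$ is an order.
We will use theorem 4.4 of \cite{milnorm},
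which says that a connected graded Hopf algebra over a field
is a free module over each Hopf subalgebra.
Ideals and modules are always graded.

\begin{proposition}
\label{order}
Let $B$ be an order, let $y\in L\cap B$ be homogeneous and nonzero,
and suppose that $N$ annihilates the torsion of $B/yB$.
Put $D=B\cap\QQ[y]$.
\begin{enumerate}
\item
For each prime $p$ there is a homogeneous $w\in D$ of positive degree
such that $D_{(p)}$ is free of finite rank over $\ZZ_{(p)}[w]$.
If $p$ does not divide $N$ then $D_{(p)}=\ZZ_{(p)}[y]$.
In particular $D$ is a finitely generated ring.
\item
If $y$ is central and the image of $B$ in $U/yU$ is Noetherian, then $B$ is Noetherian.
\end{enumerate}
\end{proposition}

\begin{proof}
The subring $D$ is a direct summand of $B$ as a group, so it is a Hopf subalgebra.
It has a basis $y^n/a_n$ with positive integers $a_n$ and $a_0=1$.
Since $U$ is free over $\QQ[y]$ the group $D/yD$ embeds in $B/yB$.
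So each $a_n/a_{n-1}$ divides $N$.

Fix $p$, let $v$ be the $p$-adic valuation, and put $h(n)=v(a_n)$.
Closure under the product and under the coproduct means that
\begin{equation}
h(m)+h(n)\leq h(m+n)\leq h(m)+h(n)+v\binom{m+n}{m}
\end{equation}
The last term is the number of carries in the addition of $m$ and $n$ in base $p$.
So if $n$ has digits $n_i$ then $h(n)=\sum_in_ih(p^i)$.
The numbers $\epsilon_i=h(p^{i+1})-ph(p^i)$ are nonnegative, and for every $j$ we get
\begin{equation}
h(1)+\sum_{i<j}\epsilon_i=h(p^j)-h(p^j-1)\leq v(N)
\end{equation}
Hence there is a $j$ such that $\epsilon_i=0$ for all $i\geq j$.
Then $h(n+p^j)=h(n)+h(p^j)$ for all $n$, and we can take $w=y^{p^j}/a_{p^j}$.
If $v(N)=0$ then $h=0$.
This proves the first part.

For every $p$ the algebra $B\otimes\FF_p$ is free over $D\otimes\FF_p$.
So $B/D^+B$ has the same Poincar\'e series over each $\FF_p$ as over $\QQ$.
It is therefore torsion free, and coincides with the image of $B$ in $U/yU$.
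The ideal $D^+B$ is generated by finitely many central elements of positive degree.
The graded ring associated to its powers is thus a quotient
of a polynomial ring over $B/D^+B$, and is Noetherian.
Since the filtration by these powers is finite in each degree, $B$ is Noetherian too.
\end{proof}

\subsection{Lifting bounded torsion.}

A graded module can have unbounded torsion
although its quotient by an operator has bounded torsion.
The next proposition says that the coproduct prevents this for loop spaces.

We use the mod $p$ Bockstein spectral sequence $\{E^s\}_{s\geq1}$ of $\Omega E$.
By \cite{browder} it is a spectral sequence of Hopf algebras,
with $E^\infty=\bar H\otimes\FF_p$.
Reduction gives ring maps $H\to E^s$ with kernel $pH+H[p^{s-1}]$,
where $H[t]$ is the subgroup annihilated by $t$.

\begin{proposition}
\label{lift}
Let $y\in H$ be the Hurewicz image of an element of infinite order of $\pi_*(\Omega E)$.
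If $H/yH$ has bounded torsion then so has $H$.
\end{proposition}

\begin{proof}
Let $N$ annihilate the torsion of $H/yH$, and hence that of $\bar H/y\bar H$.
Fix a prime $p$ and localize at $p$.
Apply proposition \ref{order} to $B=\bar H$, and denote a lift of $w$ to $H$ also by $w$.
If $p$ does not divide $N$ we take $w=y$.

\emph{Step 1. There is a $c$ such that $p^c$ annihilates the torsion of $H/wH$.}
We have $N_1y^m=N_2w$ in $H$ for certain positive integers $m,N_1,N_2$.
If $z\in H$ is torsion modulo $wH$ then it lies rationally in $y^mU$.
So $Nz=yz_1$, where $z_1$ lies rationally in $y^{m-1}U$.
By repeating this we get $N^mz\in y^mH$, and so $N_1N^mz\in wH$.

\emph{Step 2. There is a $d\geq0$ such that multiplication by $w$
is injective on $E^s$ for all $s>d$.}
The Hopf subalgebra $D\otimes\FF_p$ of $E^\infty$ is commutative and finitely generated.
So it has a presentation as an associative algebra
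with generators and relations in degrees $\leq n_0$, for some $n_0\geq|w|$.
Choose $d$ such that $p^d$ annihilates the torsion of $H$ in degrees $\leq n_0$.
For $s>d$ the Hopf algebras $E^s$ and $E^\infty$ agree in these degrees.
We therefore get a map of Hopf algebras
\begin{equation}
D\otimes\FF_p\to E^s
\end{equation}
Its image lies in the image of $H$, which maps onto $E^\infty$,
and the composite is the inclusion of $D\otimes\FF_p$ in $E^\infty$.
So the map is injective, and $E^s$ is free over $D\otimes\FF_p$.
Since $w$ is not a zero divisor in $D\otimes\FF_p$ the claim follows.

If $p$ does not divide $N$ we can take $c=0$, and also $d=0$.
Indeed $y$ is primitive in every $E^s$, and it is not nilpotent there
since it is not nilpotent in $E^\infty$.
So it generates a polynomial Hopf subalgebra of every $E^s$.

\emph{Step 3. If $wu\in p^jH+H[p^d]$ then $u\in p^jH+H[p^d]$.}
This is trivial for $j=0$.
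For $j>0$ we may assume by induction that $u=p^{j-1}u'$.
Then $wu'\in pH+H[p^{d+j-1}]$, which says that $wu'$ vanishes in $E^{d+j}$.
By step 2 we have $u'\in pH+H[p^{d+j-1}]$, and the claim follows.

\emph{Step 4. The torsion of $H$ is annihilated by $p^{c+d}$.}
We use induction on the degree of a torsion element $z$.
By step 1 we have $p^cz=wu$ for some $u$,
and $u$ is torsion because $w$ is not a zero divisor in $U$.
By step 3 we can write $u=p^cu'+t$ with $p^dt=0$.
Then $u'$ is a torsion element of lower degree than $z$, and so
\begin{equation}
p^{c+d}z=w\,p^{c+d}u'=0
\end{equation}

Thus the $p$-torsion of $H$ is bounded for every $p$,
and vanishes unless $p$ divides $N$.
\end{proof}

\subsection{Climbing the tower.}

\begin{proposition}
\label{climb}
Let $E=E_i$ be a stage of the tower (\ref{tower}).
Then $H$ has bounded torsion,
and every order $B\subset\bar H$ for which $\bar H/B$ has finite exponent is Noetherian.
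\end{proposition}

\begin{proof}
For $i=0$ this follows from proposition \ref{stable}, since $\bar H=\ZZ$.
Let $i>0$, and write $H'=H_*(\Omega E_{i-1})$.
Let $y\in H$ be the Hurewicz image of the adjoint of the fibre $S^{k_i}\to E_i$.
By remark \ref{top} it is nonzero in $L$ and of top degree, hence central in $U$.

The Wang sequence of the principal fibration
$\Omega E_i\to\Omega E_{i-1}\to S^{k_i}$ has the form
\begin{equation}
\cdots\to H\xrightarrow{\ y\ }H\to H'\to H\xrightarrow{\ y\ }H\to\cdots
\end{equation}
(It does not matter on which side $y$ multiplies,
as inversion of loops reverses products and sends $y$ to $-y$.)
So $H/yH$ embeds in $H'$, and has bounded torsion by induction.
By proposition \ref{lift} the same is true for $H$.

The cokernel of $H\to H'$ is the annihilator of $y$.
It consists of torsion elements and therefore has finite exponent.
Now let $B\subset\bar H$ be an order which contains $M\bar H$ for some integer $M>0$.
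Its image in $U/yU=H'\otimes\QQ$ is an order in $\bar H'$ with quotient of finite exponent,
and so is Noetherian by induction.
Put $y'=My\in B$.
If $N$ annihilates the torsion of $\bar H/y\bar H$
then $M^2N$ annihilates the torsion of $B/y'B$.
So $B$ is Noetherian by proposition \ref{order}.
\end{proof}

\subsection{The proof of theorem \ref{homology}.}

First we show that the last assertion follows from the first two.
Let $H=H_*(\Omega Y)$ have bounded torsion and let $\bar H$ be Noetherian.
Call an $H$-module \emph{small} if it has bounded torsion
and its quotient by the torsion is finitely generated.
Submodules of small modules are small.
So are quotients, because a finitely generated $\bar H$-module
has a finitely generated, hence bounded, torsion submodule.
Extensions of small modules are small as well.
Indeed if $M/M'$ has torsion annihilated by $N$,
then modulo torsion the kernel of $M\to M/M'$ is carried into $M'$
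by the injective map $N$.

Let $F$ be the homotopy fibre of a map $K\to Y$ with $K$ finite.
It is a principal $\Omega Y$-fibration over $K$.
The skeleta of $K$ give a finite filtration of $F$,
whose relative homology groups are finitely generated free $H$-modules.
So $H_*(F)$ is small.

Now let $Y$ be elliptic, and take $Z\to Y$ and $E_r$ as in theorem \ref{structure}.
The ring $H_*(\Omega Z)$ is a retract of $H_*(\Omega E_r)$.
So by proposition \ref{climb} the first two assertions hold for $Z$.
The fibre $K$ of $Z\to Y$ is a finite complex,
and the homotopy fibre of $K\to Z$ is $\Omega Y$,
with $\Omega Z$ acting by multiplication.
Therefore $H_*(\Omega Y)$ is a small module over $H_*(\Omega Z)$.
This gives the first two assertions for $Y$.
\qed

\section{Rack spaces.}

\subsection{The monoid and its delooping.}

Let $X$ be a finite rack with $k$ orbits, represented by $x_1,\dots,x_k$.
For $x$ in the $i$-th orbit put $\eta(x)=(\sigma_x,e_i)\in\Inn(X)\times\ZZ^k$,
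where $e_i$ is the $i$-th basis vector.
Let $G$ be the group generated by these elements.
It acts on $X$ through $\Inn(X)$, and $\eta(xg)=g^{-1}\eta(x)g$.
So the stabilizer $H_i$ of $x_i$ commutes with $\eta_i=\eta(x_i)$.

For a right $G$-set $S$ the space $B(S;X)$ consists of points
$[s;t_1,z_1,\dots,t_n,z_n]$ with $s\in S$, $t_j\in[0,1]$ and $z_j\in X$.
If $t_j=0$ the pair $t_j,z_j$ may be erased.
If $t_j=1$ it may be erased after letting $\eta(z_j)$ act on $s,z_1,\dots,z_{j-1}$.
For a one point set $S$ this is the rack space $BX$.
By \S2.5 of \cite{clauwens} the space $M=B(G;X)$ is a connected monoid under
\begin{equation}
[g;t_1,z_1,\dots]\cdot[g';t'_1,z'_1,\dots]=[gg';t_1,z_1g',\dots,t'_1,z'_1,\dots]
\end{equation}
The subgroup $G$ of vertices acts freely from the left, and $B(S;X)=S\times_GM$.

\begin{definition}
For subgroups $\Lambda_i\subset H_i$ let
\begin{equation}
A(\Lambda)=BG\cup\coprod_{i=1}^kB\Lambda_i\times D^2
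\end{equation}
where $B\Lambda_i\times S^1$ is attached by the homomorphism
$\Lambda_i\times\ZZ\to G$ given by $(h,n)\mapsto h\eta_i^n$.
We write $A$ for $A(H)$.
\end{definition}

These spaces are simply connected, since the conjugates of the $\eta_i$ generate $G$.
For connected quandles the following proposition is in \cite{nosaka},
with a different proof.
For conjugation quandles the space $A$ goes back to \cite{evw}.

\begin{proposition}
\label{deloop}
The rack space $BX$ is the homotopy fibre of $BG\to A$.
\end{proposition}

\begin{proof}
The path $\ell_i(t)=[1;t,x_i]$ in $M$ runs from $1$ to $\eta_i$ and commutes with $H_i$.
Choose an $H_i$-equivariant homotopy $\phi_t\colon EG\to EG$
from the identity to right multiplication by $\eta_i^{-1}$.
The formula
\begin{equation}
\label{glue}
([e,m],t)\mapsto[\phi_t(e),\ell_i(t)m]
\end{equation}
defines a map $(EG\times_{H_i}M)\times S^1\to EG\times_GM$.
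It covers the attaching map of $BH_i\times D^2$, up to a reflection of the disc,
and it is a homotopy equivalence on each fibre.
Use it to attach $(EG\times_{H_i}M)\times D^2$ to $EG\times_GM$ for every $i$,
and call the result $P$.
By the cube theorem \cite{mather} the map $P\to A$ has homotopy fibre $M$,
and its homotopy pullback to $BG$ is $EG\times_GM\simeq BX$.
It remains to show that $P$ is contractible.

Since $G$ acts freely on $M$ we may omit $EG$.
Then $P$ becomes $BX\cup(B(X;X)\times D^2)$, with attaching map
\begin{equation}
([x;t_1,z_1,\dots,t_n,z_n],t)\mapsto[t,x,t_1,z_1,\dots,t_n,z_n]
\end{equation}
This gives a bijection from the cells $e\times e^1$ of $B(X;X)\times S^1$
to the cells of $BX$ of positive dimension.
So the boundary map from the chains of $(P,BX)$ to the reduced chains of $BX$
is an isomorphism, and $P$ is acyclic.
Finally $\pi_1(P)$ is a quotient of the abelian group $\pi_1(M)$, and so is trivial.
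\end{proof}

\subsection{A finite model.}

\begin{proposition}
\label{finite}
Suppose that $A(\Lambda)$ has the rational homology of $S^3$.
Then for every subgroup $\Gamma\subset G$ the homology of the homotopy fibre
of $B\Gamma\to A(\Lambda)$ has bounded torsion.
Moreover the homotopy groups of $A(\Lambda)$ satisfy the bound of theorem \ref{homotopy}.
\end{proposition}

\begin{proof}
Embed $\Inn(X)$ in some $U(n)$, and $U(n)$ in $K=SU(n+1)$.
This gives a homomorphism $G\to K$.
The image of $\eta_i$ in $U(n)$ has a skew hermitian logarithm which is a polynomial in it.
So it is joined to $1$ by a path which commutes with the image of $H_i$.
Formula (\ref{glue}), with $K$ in place of $M$, now extends the bundle
$EG\times_GK\to BG$ to a principal $K$-bundle $Y\to A(\Lambda)$.

For any subgroup $\Gamma\subset G$ the space $Y_\Gamma=EG\times_\Gamma K$ is a finite complex.
Indeed up to homotopy it fibres over the torus which classifies the image of $\Gamma$ in $\ZZ^k$,
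and the fibre is the closed manifold $(\Gamma\cap\Inn(X))\backslash K$.
So $Y$, which is a homotopy pushout of such spaces and their products with a circle,
is a finite complex.
It is simply connected and has finite dimensional rational homotopy,
since this is true for $K$ and for $A(\Lambda)$.

The maps $B\Gamma\to A(\Lambda)$ and $Y_\Gamma\to Y$ have the same homotopy fibre,
so the first assertion follows from theorem \ref{homology}.
The second follows from theorem \ref{homotopy} for $K$ and $Y$
and the exact homotopy sequence.
\end{proof}

\subsection{The proof of theorem \ref{racks}.}

The projection $G\to\ZZ^k$ is onto and has finite kernel.
So each subgroup of $G$ has the same rational homology as its image.
The $H_i$ have finite index.
We will also use that the homotopy pushout of the multiplication
$S^1\times S^1\to S^1$ and the inclusion $S^1\times S^1\to S^1\times D^2$ is $S^3$.

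Suppose that $X$ is connected.
The projection $G\to\ZZ$ gives a map from $A$ to this pushout,
and by the Mayer-Vietoris sequence it is a rational homology equivalence.
So propositions \ref{deloop} and \ref{finite} show that $H_*(BX)$ has bounded torsion.
They also give the bound on $\pi_n(BX)\cong\pi_{n+1}(A)$ for $n\geq2$.

Now suppose that $X$ is a quandle with two orbits.
Then $\eta_i\in H_i$, so that $H_i=\Lambda_i\times\langle\eta_i\rangle$,
where $\Lambda_i$ consists of the elements of $H_i$
whose $i$-th coordinate in $\ZZ^2$ vanishes.
Put $A'=A(\Lambda)$.
The projection $G\to\ZZ^2$ gives a rational homology equivalence
\begin{equation}
A'\to(S^1\times S^1)\cup(D^2\times S^1)\cup(S^1\times D^2)=S^3
\end{equation}
So proposition \ref{finite} applies to $A'$.
Let $F_G$ be the homotopy fibre of $BG\to A'$,
and let $F$ be the disjoint union of the homotopy fibres of the maps $B\Lambda_i\to A'$.
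The homology of both spaces has bounded torsion.

The attaching map of $BH_i\times D^2=B\Lambda_i\times S^1\times D^2$
factors through $B\Lambda_i\times S^1$ by multiplication of the two circles.
So $A$ is obtained from $BG$ by attaching $B\Lambda_i\times S^3$ along $B\Lambda_i\times S^1$.
The map $S^1\to S^3$ extends over $D^2$, and attaching $B\Lambda_i\times D^2$ gives $A'$.
Thus
\begin{equation}
A\simeq A'\cup_{\coprod B\Lambda_i}\coprod_iB\Lambda_i\times S^3
\end{equation}
compatibly with the maps from $BG$.
Projecting away $S^3$ gives a retraction $A\to A'$,
and by the cube theorem its homotopy fibre is $S^3\wedge F_+$.
The maps $BG\to A\to A'$ and proposition \ref{deloop} give a fibration sequence
\begin{equation}
BX\to F_G\to S^3\wedge F_+
\end{equation}
The second map is null homotopic, since $BG\to A$ factors through the section $A'\to A$.
Therefore
\begin{equation}
BX\simeq F_G\times\Omega(S^3\wedge F_+)
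\end{equation}
The homology of the second factor is the sum of the reduced homologies
of the smash powers of $S^2\wedge F_+$.
By the K\"unneth theorem any integer which annihilates the torsion
of $H_*(F_G)$ and of $H_*(F)$ annihilates that of $H_*(BX)$.
\qed

\begin{remark}
For a quandle with three or more orbits the space $A'$
has infinite dimensional rational homotopy,
and the results of this paper do not apply to it.
\end{remark}

\end{document}
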